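\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newcommand{\Sc}{\operatorname{Scal}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\waist}{\operatorname{waist}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbf M}
\newcommand{\eps}{\varepsilon}

\title[Waists of maps and waists of cycles]
{Waists of maps, waists of cycles, and Gromov's area conjecture for positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed oriented Riemannian $n$-manifold and let $1\le k\le n-3$.
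We prove that a sweepout of $M$ by integral $k$-cycles can be replaced by the
fibers of a single map to $\R^{n-k}$. The loss of volume is arbitrarily small
when the sweepout is continuous in mass. Thus Gromov's waist equals the
Almgren--Pitts width in codimension at least three. For spin manifolds of
dimension at least five, the same method shows that the area part of Gromov's
waist conjecture for positive scalar curvature is equivalent to a homological
statement. The proof realizes a chain map by a continuous map on a fine
skeleton and confines the remaining topology to a set of negligible volume.
\end{abstract}

\maketitle

\section{Introduction}

A recurring theme of Gromov's \emph{Four lectures on scalar curvature} is that
a manifold with $\Sc\ge\sigma>0$ should be small in the sense of area. The
obstructions by $K$-area in \cite[\S4.7]{GromovFour}, recently extended by Chow
to sets escaping to infinity \cite{Chow}, exclude certain kinds of largeness.
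The waist conjecture \cite[\S3.10]{GromovFour} describes the expected smallness
directly: there should be a map to a polyhedron of dimension $n-2$ whose fibers
have diameter at most $C_n/\sqrt\sigma$ and area at most $C_n/\sigma$. The
diameter bound on its own is now known \cite{OpenAI}.

An area bound can be formulated in two ways. The conjecture asks for the fibers
of a map, so that each point lies on exactly one surface. Min-max theory works
with families of cycles, which may cross and fold back over one another. In this
paper we show how to pass from cycles to fibers. We do not prove the waist
conjecture itself.

Let $M^n$ be a closed connected oriented Riemannian manifold, and put $d=n-k$. A
map from a simplicial complex to $\R^d$ is \emph{generic} if it is affine on
simplices and its values at the vertices are in general position. Define
\[
 \waist_k(M)=\inf_F\,\sup_{y\in\R^d}\vol_k F^{-1}(y),
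\]
where $F:M\to\R^d$ is generic for some $C^1$ triangulation of $M$. A
\emph{sweepout} is a map $z$ from $I^d$ to the space of integral $k$-cycles
which is continuous in the flat norm, vanishes on $\partial I^d$, and
corresponds to $[M]$ under Almgren's isomorphism \cite{Almgren}. We write $\M$
for mass and $C_n$ for constants depending only on $n$.

\begin{theorem}\label{thm:main}
Suppose that $1\le k\le n-3$, and let $z$ be a sweepout with
$\sup\M(z)\le W$.
\begin{enumerate}[leftmargin=2.8em]
\item[\textup{(M)}] If $z$ is continuous in the mass norm, then
$\waist_k(M)\le W$.
\item[\textup{(F)}] In general, $\waist_k(M)\le C_nW$.
\end{enumerate}
\end{theorem}

The reverse inequality is the classical one. The fibers of a generic map form a
sweepout, and the interpolation theory of Almgren and Pitts
\cite{Almgren,Pitts} makes it continuous in mass at arbitrarily small cost. We
do not use this in our proofs. Together with (M), it shows that \emph{the waist
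equals the Almgren--Pitts width when $n-k\ge3$}.

In these codimensions, therefore, the waist cannot increase under a map of
degree one which does not increase $k$-volumes, since such a map carries
sweepouts to sweepouts. Also, for $k=1$ and $n\ge4$, a sweepout by cycles of
length at most $W$ bounds the Urysohn $(n-1)$-width by $C_nW$: collapse each
component of each fiber to a point.

For scalar curvature the relevant quantity is the area of the connected
components of the fibers. Fix a smooth triangulation $T_*$ of $M$ whose
simplices are $C_n$-bi-Lipschitz to equilateral simplices of a common size
\cite{Whitney,BDG}. A \emph{slicing} of $M$ consists of
\begin{itemize}[leftmargin=2em]
\item a finite $n$-dimensional complex $K$ with an integral cycle
$Z=\sum m_\Delta\Delta$;
\item a map $f:K\to M$, taking each simplex affinely into a simplex of $T_*$,
with $f_*[Z]=[M]$;
\item a generic map $\phi:K\to\R^d$.
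\end{itemize}
The volume of a fiber of $\phi$, or of a component $C$ of a fiber, is
$\sum_\Delta|m_\Delta|\vol_k f(\Delta\cap C)$. This is a version of the
slicings used by Gromov in \cite{Gromov101}.

\begin{theorem}\label{thm:spin}
Suppose that $M$ is spin, $n\ge5$ and $k=2$. If $M$ has a slicing in which
every component of every fiber has area at most $A$, then there is a generic
map $M\to\R^{n-2}$ in which every component of every fiber has area at most
$C_nA$. In particular, $M$ maps to a polyhedron of dimension at most $n-2$ with
all fibers of area at most $C_nA$.
\end{theorem}

\begin{corollary}\label{cor:psc}
Let $n\ge5$. The area part of the waist conjecture holds for closed spin
$n$-manifolds provided that each such manifold with $\Sc\ge1$ has a slicing by
surfaces whose components have area bounded in terms of $n$.
\end{corollary}

Conversely, a generic map on a subdivision of $T_*$ is itself a slicing. So the
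hypothesis is also necessary for the conjecture in its generic form.

Both notions of size occur in the work of Gromov \cite{GromovFilling} and Guth
\cite{Guth}, where cycles give lower bounds for maps. In codimension one,
Chambers--Liokumovich replace sweepouts by nested ones \cite{CL}.
Nabutovsky--Rotman--Sabourau compare homological sweepouts with the filling
radius and the Urysohn width \cite{NRS}. The waist conjecture is known in
dimension three by work of Liokumovich--Maximo \cite{LM} and Liokumovich--Wang
\cite{LW}. We know of no earlier upper bound for the waist in terms of the
width in higher codimension.

We borrow three ideas. Recording a map by the intersections of its fibers with
a skeleton comes from Gromov's proof of the overlap theorem
\cite{GromovSing,DKW}. Pressing fibers against a skeleton is the bending
construction of Guth \cite{Guth}. Cancelling preimages outside dimension two
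goes back to Hopf's theory of the absolute degree \cite{Epstein}.

Two difficulties stand between a sweepout and a map. First, the cycles form
several sheets over a typical point of $M$. In codimension one they can be
reordered by taking unions and intersections of the regions they bound, but
there is no such operation in higher codimension. Second, joining the sheets by
obstruction theory creates extra pieces of fibers, in numbers which we cannot
estimate.

We deal with both by using two scales. After a slicing is fixed, we intersect
it with a much finer cell decomposition of mesh $\eps$. The sheets over each
cell are joined by a complex of dimension $d-1$ whose size does not depend on
$\eps$. By general position a point of $\R^d$ meets boundedly many of these
complexes. The extra pieces of each fiber then have total volume $O(\eps^k)$.
The Hurewicz theorem is applied in degree $d-1$, and this is why we need
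$d\ge3$ and integer coefficients. We leave the case $d=2$ open.

Section~\ref{sec:real} contains this construction, in the form of a realization
theorem. Theorem~\ref{thm:main} is deduced from it in
Section~\ref{sec:cycles}, and Theorem~\ref{thm:spin} in Section~\ref{sec:spin}.
Appendix~\ref{app} collects the facts about dual cells and currents that we
use.

\textit{Disclosure of AI use.} This paper was written by Claude, an AI system.

\section{A realization theorem for slicings}\label{sec:real}

Throughout this section $k\ge1$ and $d=n-k\ge3$. Let $g_*$ be the piecewise
flat metric in which the simplices of $T_*$ are equilateral of the common size.
An edgewise subdivision of $T_*$ divides all edges into the same number of
equal parts. Its simplices have boundedly many shapes, and at most $C_n$ of
them meet at a vertex.

\subsection{Setup and statement}

\begin{setup}\label{setup}
Let $g$ be a continuous Riemannian metric with $g\le C_ng_*$, and let
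$(K,Z,f,\phi)$ be a slicing. We use the following data.
\begin{enumerate}[label=\textup{(S\arabic*)},leftmargin=3.4em]
\item\label{S:X}
$T$ is an edgewise subdivision of $T_*$ of mesh $\eps$. Its dual cell complex
is $X$, and $D_\tau$ is the cell dual to the simplex $\tau$. It is a cone from
the center $b_\tau$ of $\tau$, and it is $d$-dimensional when $\dim\tau=k$. We
write $X^j$ for the $j$-skeleton.

\item\label{S:t}
$Y$ is a subdivision of $K$ in which each $f^{-1}(D)$ is a subcomplex of
dimension at most $\dim D$. Each $\Delta\cap f^{-1}(D)$ has at most $C_n$
simplices. Intersection with $Z$ defines a chain map
\[
 t:C_*(X;\Z)\longrightarrow C_*(Y;\Z)
\]
which preserves the augmentation. The chain $t(D)$ is supported in
$f^{-1}(D)$, and its simplices in $\Delta$ have coefficients $\pm m_\Delta$.
These objects are provided by Lemma~\ref{lem:dual}.

\item\label{S:E}
For $\dim D\le d$, let $L_D$ be the $(d-1)$-skeleton of the abstract simplex
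spanned by all the vertices of $f^{-1}(D)$. Put $E=Y\cup\bigcup_DL_D$.

\item\label{S:psi}
$\psi:E\to\R^d$ is affine on simplices, and the coordinates of its values at
the vertices are algebraically independent. It is so close to $\phi$ on $Y$
that the following holds. If some simplices of $Y$ all meet one fiber of
$\psi|_Y$, or one component of a fiber, then the same is true for $\phi$.
\end{enumerate}
\end{setup}

Condition \ref{S:psi} can be met because $Y$ has finitely many sets of
simplices and a Hausdorff limit of connected sets is connected. The complex
$L_D$ is nonempty and $(d-2)$-connected. It contains $L_{D'}$ for each face
$D'$ of $D$, and it has a bounded number of vertices. Here and below,
\emph{bounded} means bounded in terms of $n$ and the slicing, independently of
$\eps$.

Suppose that $\psi=\rho\circ r$, where $r:E\to P$ and $\rho:P\to\R^d$ are
continuous. Write $t(D)=\sum_\beta t_{D,\beta}\,\beta$, and for $p\in P$ define
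\begin{equation}\label{eq:V}
 V(p)=\sum_{\dim\tau=k}\vol_g(\tau)
 \sum_{\beta:\ p\in r(\operatorname{int}\beta)}|t_{D_\tau,\beta}| .
\end{equation}

\begin{theorem}\label{thm:real}
Assume Setup~\ref{setup}. Let $P$ be a compact $(d-1)$-connected polyhedron,
and let $\psi=\rho\circ r$ with $\rho$ finite-to-one. Suppose that every map
$X^d\to P$ which extends over $X^{d+1}$ also extends over $M$. Then there is a
generic map $F:M\to\R^d$ such that every component $C$ of every fiber satisfies
\begin{equation}\label{eq:real}
 \vol_g(C)\le\sup_{p\in P}V(p)+N\eps^k,
\end{equation}
where $N$ is bounded. If $\rho$ is injective, \eqref{eq:real} holds for entire
fibers.
\end{theorem}

The proof has three steps. We construct a map $s:X^d\to E$ which induces $t$ on
$d$-cells without cancellation. We check that the rest of $s$ is negligible by
general position. Finally we extend $\psi\circ s$ over the higher cells so that
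a preimage point in $D_\tau$ contributes about $\vol_g(\tau)$ to a fiber.

The following estimate relates \eqref{eq:V} to the slicing.

\begin{lemma}\label{lem:count}
Let $C$ be a fiber of $\phi$, or a component of one, and let $\Delta$ be an
$n$-simplex of $K$. The sum of $\vol_g(\tau)|t_{D_\tau,\beta}|$ over all $\tau$
and all $d$-simplices $\beta\subset\Delta$ meeting $C$ is at most
\[
 |m_\Delta|\bigl(C_n\vol_{g_*}f(\Delta\cap C)+O(\eps)\bigr),
\]
uniformly in $C$.
\end{lemma}

\begin{proof}
The set $\Pi=f(\Delta\cap C)$ is convex, has dimension at most $k$, and lies in
one simplex of $T_*$. By Steiner's formula it meets at most
$C_n\eps^{-k}\vol_{g_*}\Pi+O(\eps^{1-k})$ cells of $X$. By \ref{S:t}, each of
these cells contributes at most $C_n|m_\Delta|\eps^k$.
\end{proof}

\subsection{A map on the skeleton}

\begin{proposition}\label{prop:skeleton}
There are a triangulation of $X^d$, with boundedly many simplices in each cell,
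and a simplicial map $s:X^d\to E$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.8em]
\item Each $d$-cell $D$ contains disjoint \emph{marked} $d$-simplices,
$|t_{D,\beta}|$ of them for each $\beta$. These are mapped isomorphically onto
$\beta$, with degree equal to the sign of $t_{D,\beta}$.
\item Every other simplex of a cell $D$ is mapped into $L_D$.
\end{enumerate}
\end{proposition}

\begin{proof}
For each cell $D$ of dimension at most $d-1$, send its center to a vertex of
$L_D$. This defines a simplicial map $s_0$ on the derived subdivision of
$X^{d-1}$, with $s_0(D)\subset L_D$. We use the same letter for the induced
chain map.

Both $s_0$ and $t$ preserve the augmentation, and the reduced homology of $L_D$
vanishes in degrees at most $d-2$. By induction on $\dim D\le d-2$, we can
therefore choose chains $c(D)\in C_{\dim D+1}(L_D)$ with
\begin{equation}\label{eq:homotopy}
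 \partial c(D)=s_0(D)-t(D)-c(\partial D).
\end{equation}
Set $s=s_0$ on $X^{d-2}$.

Let $\dim D=d-1$. By \eqref{eq:homotopy}, the chain
$t(D)+c(\partial D)-s_0(D)$ is a $(d-1)$-cycle of $L_D$. Since $d-1\ge2$, the
Hurewicz theorem gives $\pi_{d-1}(L_D)\cong H_{d-1}(L_D)$. We add the
corresponding sphere to $s_0|_D$. The relative simplicial approximation theorem
\cite{Zeeman} makes the result simplicial without changing the map or the
triangulation on $\partial D$. As $L_D$ has no $d$-simplices, the new map
satisfies
\begin{equation}\label{eq:codim1}
 s(D)=t(D)+c(\partial D)
\end{equation}
as a chain.

Let $\dim D=d$. Summing \eqref{eq:codim1} over the faces of $D$ gives
\[
 s(\partial D)=t(\partial D)=\partial t(D).
\]
Subdivide the interior of $D$, choose the required number of disjoint interior
simplices, and map them as in (i). Let $D^-$ be the complement of their
interiors. Then $s$ maps $\partial D^-$ into $L_D$, and the image of
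$[\partial D^-]$ is $s(\partial D)-\partial t(D)=0$. The space $D^-$ is obtained
from its boundary by attaching arcs and one $d$-cell, and $L_D$ is simply
connected. By the Hurewicz theorem again, $s$ extends to $D^-\to L_D$. We make
it simplicial relative to $\partial D^-$ by \cite{Zeeman}.

It remains to bound the number of simplices. The data for a cell $D$ consist of
its triangulated boundary, the complex $L_D$, the chains $t$ and $c$ on its
faces, and the map already defined on $\partial D$. By \ref{S:t} and induction
on dimension, these data have bounded size and bounded coefficients. They
therefore fall into finitely many combinatorial types, independently of $\eps$.
Fixing one solution for each type bounds the output at every step.
\end{proof}

\subsection{General position}

\begin{lemma}\label{lem:thin}
For every $y\in\R^d$, at most $C_n$ cells $D$ satisfy $y\in\psi(L_D)$.
\end{lemma}

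\begin{proof}
For each such cell choose a simplex $\lambda_D$ of $L_D$ with
$y\in\psi(\lambda_D)$. These simplices have dimension at most $d-1$. By
algebraic independence, the images of $d+1$ pairwise disjoint simplices of this
kind have no common point. A maximal disjoint subfamily of the $\lambda_D$ thus
has at most $d^2$ vertices in all, and every $\lambda_D$ contains one of them.
A vertex $v$ belongs to $L_D$ only if $f(v)\in D$, and a point of $M$ lies in at
most $2^{n+1}$ cells.
\end{proof}

\subsection{Proof of the realization theorem}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
By Proposition~\ref{prop:skeleton}, $s(D)=t(D)$ as a chain for every $d$-cell.
If $\dim D=d+1$, then $s(\partial D)=\partial t(D)$ is null-homologous in $E$.
Since $P$ is $(d-1)$-connected, $r\circ s$ extends over $X^{d+1}$. By
hypothesis it extends over $M$.

Since $P$ is compact and $\rho$ is finite-to-one, connected subsets of $P$ with
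small $\rho$-image are small. We can therefore choose $\eta>0$ with the
following property.
\begin{enumerate}[leftmargin=2.8em]
\item[$(*)$] Let $B\subset P$ be connected and
$\operatorname{diam}\rho(B)\le4\eta$. Then those of the sets $rs(\alpha)$,
$\alpha$ a simplex of $X^d$, which meet $B$ have a common point.
\end{enumerate}
If $\rho$ is injective, we can omit the word ``connected''.

\emph{Step 1: shells and cores.}
We construct a continuous map $G:M\to P$ and a piecewise affine map
$F_0:M\to\R^d$ with $|F_0-\rho G|<\eta$. On $X^{d-1}$ put $G=rs$ and
$F_0=\psi s$. We then treat the cells of dimension $j=d,\dots,n$ in turn, using
small numbers $\theta_j>0$.

Let $D$ be a $j$-cell with center $b$. Its \emph{core} is $b+\theta_j(D-b)$.
The remainder of $D$ is its \emph{shell}, parametrized by
\begin{equation}\label{eq:shell}
 \partial D\times[\theta_j,1]\ni(x,u)\longmapsto b+u(x-b).
\end{equation}
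On the shell we let $G$ and $F_0$ be independent of $u$. We triangulate the
product of each simplex of $\partial D$ with the interval without adding
vertices. The map \eqref{eq:shell} is only piecewise smooth. We replace it,
relative to both ends, by a piecewise linear homeomorphism which is as close as
we wish in the piecewise $C^1$ sense \cite{Munkres}. This has an arbitrarily
small effect on the volumes below.

If $j=d$, we put on the core a rescaled copy of the triangulation of $D$ and of
the maps $rs$ and $\psi s$. If $j>d$, then by induction $G|_{X^{j-1}}$ extends
over $M$. We put on the core a rescaled copy of this extension on $D$. In both
cases the new map on $X^j$ is homotopic to one which extends over $M$, so the
induction continues.

For $j>d$, we define $F_0$ on the core by piecewise linear approximation of
$\rho G$, relative to the boundary. This approximation may subdivide the
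boundary. We therefore insert one more collar inside the core. On it both maps
are independent of the collar coordinate, and its triangulation joins the
original one to the subdivision. All choices in the core are made before
rescaling, so they do not depend on $\theta_j$.

In the end $M$ is divided into cells $\alpha\times I^{n-j}$. Here $\alpha$ is
either a $(d-1)$-simplex of $X^{d-1}$, with $j=d-1$, or a $j$-simplex in the
core of a $j$-cell, with $j\ge d$. Each $\alpha$ gives at most $C_n$ such cells,
and each cell consists of at most $C_n$ simplices. On $\alpha\times I^{n-j}$
the maps $G$ and $F_0$ depend only on the first factor.

Let $F$ be obtained from $F_0$ by a very small generic perturbation at the
vertices. A fiber of $F$ meets each simplex in an affine section of dimension
at most $k$.

\emph{Step 2: the volume in one cell.}
Suppose first that $j>d$. The parametrization of $\alpha\times I^{n-j}$ has
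derivative $O(\theta_j)$ in the directions of $\alpha$, and there are only
$n-j\le k-1$ other directions. Every affine section of dimension $k$ therefore
has volume $O(\theta_j)$. When $\theta_j$ is chosen, the number of these cells
is already bounded in terms of earlier choices. So we can make the total
contribution of all cells with $j>d$ smaller than $\eps^k$ for every fiber.

If $j\le d$, the parametrization is $C_n\eps$-Lipschitz on a standard cell.
Hence the cells over $\alpha$ contribute at most $C_n\eps^k$ to any fiber.

Now let $\alpha$ be a marked simplex in the core of $D_\tau$. Then $F_0$ is
injective on $\alpha$. A fiber of $F$ thus meets $\alpha\times I^k$ in a graph
of arbitrarily small slope over a subset of $I^k$. The cells over $\alpha$
correspond to the flags $\tau\supset\tau_{k-1}\supset\dots\supset\tau_0$ of
faces. By \eqref{eq:shell}, the set $\{x\}\times I^k$ lies in the simplex
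\[
 [x,b_{\tau_{k-1}},\dots,b_{\tau_0}].
\]
As $\theta_d\to0$ we have $x\to b_\tau$, and these simplices converge to those
of the derived subdivision of $\tau$. So the cells over $\alpha$ contribute at
most $\vol_g(\tau)+\zeta$ to any fiber, where $\zeta$ is as small as we wish.
We take $\zeta$ times the number of marked simplices to be less than $\eps^k$.

\emph{Step 3: the count.}
Let $C$ be a component of a fiber of $F$, or an entire fiber if $\rho$ is
injective. We have $|F-\rho G|<2\eta$, so $(*)$ applies to $B=G(C)$. Hence there
is $p\in P$ such that $p\in rs(\alpha)$ whenever $j\le d$ and a cell over
$\alpha$ meets $C$.

The marked simplices with $p\in rs(\operatorname{int}\alpha)$ contribute at most
$V(p)+\eps^k$. Any other such $\alpha$, lying in the cell $D$, satisfies
$\rho(p)\in\psi(L_D)$. By Lemma~\ref{lem:thin} and
Proposition~\ref{prop:skeleton}, the number of these $\alpha$ is bounded. Step~2
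now gives \eqref{eq:real}.

The simplices on which $F$ is affine are embedded in $M$ by piecewise linear
maps. To finish, we pass to a linear subdivision and perturb $F$ once more to
make it generic there. Since $F$ has rank $d$ on each $n$-simplex, the new
fibers lie in graphs of arbitrarily small slope over the old affine sections.
So the estimates persist.
\end{proof}

\section{Proof for sweepouts by cycles}\label{sec:cycles}

We first replace the sweepout by simplicial chains and then assemble these into
a slicing. Let $T_0$ be an edgewise subdivision of $T_*$ of mesh $\eps_0$. For a
simplicial chain $A$, write $\|A\|$ for the sum of the absolute values of its
coefficients.

Divide $I^d$ into small cubes. We recall the construction of Almgren's
isomorphism \cite{Almgren}. It assigns to each $j$-dimensional cell $q$ of the
grid an integral $(k+j)$-current $B_q$, with
\[
 B_v=z(v)\ \text{for vertices }v,\qquad
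 \partial B_q=B_{\partial q},\qquad
 \sum_{\dim q=d}B_q=[M].
\]
Here $B_q=0$ for $q\subset\partial I^d$, and we extend the notation linearly to
chains. For $j\ge1$, the masses $\M(B_q)$ are arbitrarily small if the grid is
fine enough.

\begin{lemma}\label{lem:simplicial}
Let $\kappa>0$, and suppose that $\M(B_q)\le\kappa\eps_0^{\dim q}$ for
$\dim q\ge1$. Suppose also that
\[
 z(v)=A_v+\partial H_v,\qquad \M(H_v-H_w)\le\kappa\eps_0
\]
for adjacent vertices $v,w$, where $A_v$ is simplicial in $T_0$ and
$A_v=H_v=0$ on $\partial I^d$. Then there are simplicial $(k+\dim q)$-chains
$A_q$, vanishing on $\partial I^d$, such that
\[
 \partial A_q=A_{\partial q},\qquad \sum_{\dim q=d}A_q=[M],\qquad
 \|A_q\|\le C_n\kappa\,\eps_0^{-k}\quad(\dim q\ge1).
\]
\end{lemma}

\begin{proof}
We construct $A_q$ and $H_q$ by induction on $j=\dim q$, so that
\begin{equation}\label{eq:H}
 B_q-H_{\partial q}=A_q+\partial H_q .
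\end{equation}
By induction, the left side has the simplicial boundary $A_{\partial q}$ and
mass at most $C_n\kappa\eps_0^j$. Lemma~\ref{lem:FF} gives \eqref{eq:H} with
$\M(A_q)\le C_n\kappa\eps_0^j$ and $\M(H_q)\le C_n\kappa\eps_0^{j+1}$. Each
$(k+j)$-simplex has volume comparable to $\eps_0^{k+j}$, which proves the bound
for $\|A_q\|$.

Now sum \eqref{eq:H} over the $d$-cells. The terms $H_{\partial q}$ cancel, and
$H_q=0$ because it has dimension $n+1$. Hence $\sum A_q=[M]$.
\end{proof}

\begin{proposition}\label{prop:cycles}
In the situation of Lemma~\ref{lem:simplicial}, let $g'\le C_ng_*$ be a
continuous metric. Then there is a generic map $M\to\R^d$ all of whose fibers
have $g'$-volume at most
\[
 \max_v\M_{g'}(A_v)+C_n\kappa .
\]
\end{proposition}

\begin{proof}
For $q\not\subset\partial I^d$, let $q^*$ be the dual cube, of dimension
$d-\dim q$. Since $\partial A_q=A_{\partial q}$, the chain
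\[
 Z=\sum_q\pm A_q\times q^*
\]
in $M\times\R^d$ is an $n$-cycle for the usual choice of signs. Its projection
to $M$ is $\sum_{\dim q=d}A_q=[M]$. Let $K$ be its support, triangulated without
new vertices. Let $f$ be the first projection, and let $\phi$ be a very small
generic perturbation of the second. This is a slicing.

We apply Theorem~\ref{thm:real} with the metric $g'$, a large cube
$P\subset\R^d$, and $r=\psi$. We choose $T$ to subdivide $T_0$. It remains to
estimate $V(y)$ for $y\in\R^d$. Only cells $q$ whose duals come close to $y$
contribute. There are at most $C_n$ of these.

If $\dim q\ge1$, then $A_q\times q^*$ has at most $C_n\|A_q\|$ simplices,
counted with multiplicity. Each is projected into a simplex of $T_0$. By
\ref{S:psi} and Lemma~\ref{lem:count}, these cells contribute at most
\[
 C_n\eps_0^k\sum_q\|A_q\|+O(\eps)\le C_n\kappa+O(\eps).
\]

Next consider the terms $A_v\times v^*$. Let $a$ be a $k$-simplex of $T_0$, and
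let $A_v(a)$ be its coefficient in $A_v$. For a $k$-simplex $\tau$ of $T$, the
cell $D_\tau$ meets $a$ only if $\tau\subset a$, and then only at $b_\tau$. The
corresponding simplices $\beta$ triangulate the cubes $\{b_\tau\}\times v^*$.

The second projection is a piecewise linear embedding of the union of these
cubes. We may take $\phi$ and $\psi$ so close to it that they are embeddings
there as well. Then $y$ lies in the image of the interior of at most one such
$\beta$ for each $\tau$. These terms therefore contribute at most
\[
 \sum_a\max_{v}|A_v(a)|\,\vol_{g'}(a),
\]
where the maximum is over the vertices near $y$.

For adjacent vertices, $A_v-A_w$ is the boundary of the chain assigned to the
edge between them. Thus $\|A_v-A_w\|\le C_n\kappa\eps_0^{-k}$. The last sum is
consequently at most $\M_{g'}(A_{v_0})+C_n\kappa$ for any one vertex $v_0$ near
$y$. We conclude by taking $\eps$ small in \eqref{eq:real}.
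\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} under alternative \textup{(F)}]
Lemma~\ref{lem:FF} gives $z(v)=A_v+\partial H_v$, with $\M(A_v)\le C_nW$ and
$\M(H_v)\le C_n\eps_0W$. On a sufficiently fine grid,
Lemma~\ref{lem:simplicial} applies with $\kappa=C_nW$. Now use
Proposition~\ref{prop:cycles} for the given metric.
\end{proof}

For the sharp bound we must avoid the loss caused by approximating a smooth
surface with a staircase. We do so by flattening the staircase with a
diffeomorphism.

\begin{proof}[Proof of Theorem~\ref{thm:main} under alternative \textup{(M)}]
Let $g$ be the metric of $M$ and fix $\delta>0$. The image of $z$ is compact in
the mass norm. By Lemma~\ref{lem:discs}, there are finitely many disjoint $C^1$
discs $S_i$ such that
\begin{equation}\label{eq:discs}
 z(x)=\sum_im_i(x)S_i+R(x),\qquad m_i(x)\in\Z,\qquad \M(R(x))\le\delta
\end{equation}
for every $x\in I^d$. We take $m_i=0$ on $\partial I^d$. Since the discs are
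disjoint,
\begin{equation}\label{eq:mult}
\begin{gathered}
 \sum_i|m_i(x)|\,\M(S_i)\le W+\delta,\\
 \sum_i|m_i(x)-m_i(x')|\,\M(S_i)\le\M\bigl(z(x)-z(x')\bigr)+2\delta.
\end{gathered}
\end{equation}
In particular, the $m_i$ are bounded.

For small $\eps_0$, Lemma~\ref{lem:stairs} gives decompositions
$S_i=\Sigma_i+\partial H_i+E_i$, with $\Sigma_i$ simplicial in $T_0$. It also
gives a $C^1$ diffeomorphism $\Phi$ such that $g'=\Phi^*g\le C_ng_*$ and
\[
 \M(H_i)\le C_n\eps_0\M(S_i),\qquad \M(E_i)=O(\eps_0),\qquad
 \M_{g'}(\Sigma_i)\le\M_g(S_i)+O(\eps_0).
\]
If $\eps_0$ is small, the current $R(v)+\sum m_i(v)E_i$ has mass at most
$2\delta$. Its boundary is $-\sum m_i(v)\partial\Sigma_i$, which is simplicial.
By Lemma~\ref{lem:FF} it equals $A'_v+\partial H'_v$, with
$\M(A'_v)\le C_n\delta$ and $\M(H'_v)\le C_n\eps_0\delta$. Define
\[
 A_v=\sum_im_i(v)\Sigma_i+A'_v,\qquad H_v=\sum_im_i(v)H_i+H'_v .
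\]
Then $z(v)=A_v+\partial H_v$. The first inequality in \eqref{eq:mult} gives
\[
 \M_{g'}(A_v)\le W+C_n\delta
\]
for small $\eps_0$.

Choose the grid so fine that $\M(z(v)-z(w))\le\delta$ for adjacent vertices and
$\M(B_q)\le\delta\eps_0^{\dim q}$ for $\dim q\ge1$. The second inequality in
\eqref{eq:mult} gives $\M(H_v-H_w)\le C_n\eps_0\delta$. So
Lemma~\ref{lem:simplicial} applies with $\kappa=C_n\delta$.

Proposition~\ref{prop:cycles} now gives a generic map $F$ whose fibers have
$g'$-volume at most $W+C_n\delta$. The fibers of $F\circ\Phi^{-1}$ satisfy the
same bound for $g$. Letting $\delta\to0$ completes the proof.
\end{proof}

\section{Proof for slicings of spin manifolds}\label{sec:spin}

Now $k=2$ and $d=n-2\ge3$. To keep different components of a fiber apart, we
must use a target $P$ which is not contractible. The spin condition removes the
one obstruction that this creates.

\begin{lemma}\label{lem:steenrod}
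Let $M$ be spin, and let $P$ be a compact $(d-1)$-connected polyhedron of
dimension at most $d$. Every map $X^d\to P$ which extends over $X^{d+1}$ extends
over $M$.
\end{lemma}

\begin{proof}
Up to homotopy, $P$ is a finite wedge of $d$-spheres. The pair formed by their
product and their wedge is $(2d-1)$-connected, and $n=d+2\le2d-1$. So a map
from $M$ to the product can be deformed into the wedge relative to $X^d$. It
therefore suffices to treat $P=S^d$.

An extension over $X^{d+1}$ determines a class $u\in H^d(M;\Z)$. By Steenrod's
theorem \cite{Steenrod}, the given map on $X^d$ extends over $X^{d+2}=M$ exactly
when $\operatorname{Sq}^2u=0$ in $H^n(M;\Z/2)$. Wu's formula gives
$\operatorname{Sq}^2u=w_2(M)\smile u=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spin}]
Use the given slicing in Setup~\ref{setup}. Let $r:E\to P_0$ be the quotient
which collapses each component of each fiber of $\psi$ to a point. This is the
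Reeb space of $\psi$. It has a triangulation for which the induced map
$\rho:P_0\to\R^d$ is injective on every simplex \cite{EHP}. In particular,
$\dim P_0\le d$.

Let $P$ be obtained from $P_0$ by attaching the cone over its $(d-1)$-skeleton.
Extend $\rho$ affinely, sending the apex to a generic point. Then $P$ is
$(d-1)$-connected, $\dim P\le d$, and $\rho$ is finite-to-one. By
Lemma~\ref{lem:steenrod}, the hypotheses of Theorem~\ref{thm:real} hold.

The map $\psi$ is injective on each simplex of each $L_D$. So a fiber of $\psi$
in $E$ differs from the fiber in $Y$ by finitely many points. It follows that
$r^{-1}(p)\cap Y$ is either empty or a single component of a fiber of
$\psi|_Y$. By \ref{S:psi}, all simplices $\beta$ counted in $V(p)$ meet one
component $C$ of a fiber of $\phi$. Lemma~\ref{lem:count} gives
\[
 V(p)\le C_n\sum_\Delta|m_\Delta|\vol_{g_*}f(\Delta\cap C)+O(\eps)
 \le C_nA+O(\eps).
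\]
Since $f$ is onto, we have $A>0$. For small $\eps$, \eqref{eq:real} thus gives
a generic map $F$ whose fibers have components of area at most $C_nA$. The Reeb
space of $F$ is the required polyhedron.
\end{proof}

Corollary~\ref{cor:psc} follows from Theorem~\ref{thm:spin} by scaling.

\appendix

\section{Dual cells and approximation of currents}\label{app}

\begin{lemma}\label{lem:dual}
The centers $b_\tau$ can be chosen arbitrarily close to the barycenters so that
\ref{S:t} holds.
\end{lemma}

\begin{proof}
Let $\lambda_v$ be the barycentric coordinates of $T$, and choose weights $w_v$
close to $1$. Let $b_\tau$ be the point of $\tau$ at which the numbers
$w_v\lambda_v$, $v\in\tau$, are equal. Then
\[
 D_\tau=\{x:\ w_v\lambda_v(x)=\max_uw_u\lambda_u(x)
 \text{ for all }v\in\tau\}.
\]
Apply Sard's theorem to the ratios of the functions $\lambda_v\circ f$ on the
faces of the polytopes $\Delta\cap f^{-1}(\sigma)$, $\sigma\in T$. For generic
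weights, it shows that $f$ is transverse to the equations defining each
$D_\tau$ on each face.

Orient the pieces of $\Delta\cap f^{-1}(D)$ by the orientation of $\Delta$ and
the coorientation of $D$, and set
\[
 t(D)=\sum_\Delta m_\Delta[\Delta\cap f^{-1}(D)].
\]
Since $\partial Z=0$, we have $\partial t(D)=t(\partial D)$. If $D$ is a point,
the augmentation of $t(D)$ is $\deg f=1$.

Finally, consider the polytopes $\Delta\cap f^{-1}(\beta)$, where $\beta$ is a
simplex of the derived subdivision of $T$. Each has at most $2n+2$ facets. We
obtain $Y$ by triangulating them compatibly without new vertices.
\end{proof}

We use the deformation theorem of Federer--Fleming in the following form; see
\cite{FF} and \cite[\S29]{Simon}.

\begin{lemma}\label{lem:FF}
Let $B$ be an integral current whose boundary is zero or simplicial in $T_0$.
Then $B=A+\partial H$, where $A$ is simplicial and
\[
 \M(A)\le C_n\M(B),\qquad \M(H)\le C_n\eps_0\M(B).
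\]
Both $A$ and $H$ lie in the smallest subcomplex containing the support of $B$.
\end{lemma}

Each $n$-simplex of $T_*$ has affine coordinates in which the edgewise
subdivisions refine cubical lattices. After rescaling, these coordinates are
$C_n$-bi-Lipschitz. By a \emph{disc} we mean the graph of a $C^1$ map $\gamma$
of slope at most $C_n$ over a closed cube in a coordinate $k$-plane, contained
in the interior of an $n$-simplex.

\begin{lemma}\label{lem:discs}
Let $\mathcal K$ be a set of integral $k$-cycles which is compact in the mass
norm, and let $\delta>0$. After moving $T_*$ by a small diffeomorphism, there
are finitely many disjoint discs such that each member of $\mathcal K$ is within
$\delta$, in mass, of an integer combination of them.
\end{lemma}

\begin{proof}
Choose a finite $\delta/2$-net in $\mathcal K$, and let $\mu$ be the sum of the
mass measures of its members. By Fubini's theorem, a generic small
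diffeomorphism moves the $(n-1)$-skeleton of $T_*$ to a $\mu$-null set.

The measure $\mu$ is rectifiable. At $\mu$-almost every point there is a $C^1$
submanifold of dimension $k$ on which $\mu$ is concentrated to first order, and
on which the oriented multiplicities of the members of the net are
approximately continuous. Near such a point the submanifold is a graph of
bounded slope over some coordinate plane.

Vitali's covering theorem gives finitely many disjoint small discs of this kind
such that each member of the net is within $\delta/2$ of an integer combination
of them.
\end{proof}

\begin{lemma}\label{lem:stairs}
Let $S_i$ be finitely many disjoint discs. For small $\eps_0$ there are
decompositions $S_i=\Sigma_i+\partial H_i+E_i$, with $\Sigma_i$ simplicial in
$T_0$, and a $C^1$ diffeomorphism $\Phi$ of $M$ which is $C_n$-Lipschitz, such
that
\[
 \M(H_i)\le C_n\eps_0\M(S_i),\qquad \M(E_i)=O(\eps_0),\qquad
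 \M_{\Phi^*g}(\Sigma_i)\le\M_g(S_i)+O(\eps_0).
\]
The constants in $O(\eps_0)$ may depend on the discs.
\end{lemma}

\begin{proof}
We work near one disc $S=\{(x,\gamma(x))\}\subset\R^k\times\R^d$ and extend
$\gamma$ slightly. At the cost of a term of mass $O(\eps_0)$ in $E$, we may
suppose that the base of $S$ is a union of lattice cubes. Let $U$ be the product
of the $(k-1)$-skeleton of the lattice in $\R^k$ with $\R^d$.

Let $\alpha:\R^k\to\R^k$ act in each coordinate by collapsing the outer thirds
of each lattice interval and expanding the middle third. Choose a
$C_n$-Lipschitz map $\gamma'$, within $C_n\eps_0$ of $\gamma$, which equals a
lattice vector on the middle subcube of each lattice cube. Let $S'$ be the image
of the base under $(\alpha,\gamma')$. It consists of one horizontal lattice cube
over each cube of the base, together with a current in $U$. The linear homotopy
from $S$ to $S'$ has mass at most $C_n\eps_0\M(S)$, and its restriction to the
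boundary has mass $O(\eps_0)$.

The cycle $\partial S'$ lies in $U$ and has bounded mass. By
Lemma~\ref{lem:FF}, we can make it simplicial by adding to $S'$ a current in $U$
of mass $O(\eps_0)$. Then we apply Lemma~\ref{lem:FF} to the part of $S'$ in
$U$. This gives the decomposition. The chain $\Sigma$ lies within $O(\eps_0)$ of
$S$, and it consists of the horizontal cubes and a simplicial chain in $U$.

Let $\chi(x)$ be a cutoff equal to $1$ near the base. Let $\vartheta$ be a
nonincreasing cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a
small fixed $R>0$ and $0\le u\le1$, define
\[
 \Phi_u\bigl(x,\gamma(x)+w\bigr)
 =\Bigl(x,\ \gamma(x)+\bigl(1-(1-u)\chi(x)\vartheta(|w|/R)\bigr)w\Bigr).
\]
If the support of $\chi$ is close to the base and $R$ is small, the maps for the
different discs have disjoint supports and are $C_n$-Lipschitz. They are
diffeomorphisms for $u>0$.

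For $\eps_0\ll R$, the map $\Phi_0$ projects $\Sigma$ vertically onto the graph.
The horizontal cubes cover $S$ once. The part in $U$ is mapped into a set of
dimension $k-1$. Since $\Phi_u\to\Phi_0$ in $C^1$, the last estimate holds with
$\Phi=\Phi_u$ for sufficiently small $u>0$.
\end{proof}

\end{document}
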